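\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{notation}[subsubsection]{Notation}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{question}[subsubsection]{Question}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\cM}{\mathscr M}
\newcommand{\cL}{\mathscr L}
\newcommand{\cS}{\mathscr S}
\newcommand{\cP}{\mathscr P}
\newcommand{\cG}{\mathscr G}
\newcommand{\cF}{\mathscr F}
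\newcommand{\cK}{\mathscr K}
\newcommand{\cE}{\mathscr E}
\newcommand{\cN}{\mathscr N}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Surj}{Surj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Kum}{Kum}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Hur}{Hur}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\title{Homological stability for Selmer spaces and the Bhargava--Shankar conjecture over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the moments of the $\nu$-Selmer group in the family of all elliptic curves over $\FF_q(t)$, where $\nu$ is odd and $q$ is fixed, prime to $|\SL_2(\ZZ/\nu)|$, and large in terms of the moment. They are the moments predicted by Poonen--Rains and Bhargava--Kane--Lenstra--Poonen--Rains. In particular, the average size of the $\nu$-Selmer group is the sum of the divisors of $\nu$, as conjectured by Bhargava--Shankar. We deduce this from a homological stability theorem: in a linear range, every component of a Selmer space has the cohomology of the underlying space of Weierstrass equations.
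\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Landesman and Levy \cite{LLa}, extending work of Ellenberg, Venkatesh and Westerland \cite{EVW}, proved that a component of a Hurwitz space has the stable rational homology of a configuration space. This determines many averages over $\FF_q(t)$ for a fixed large $q$, provided the branch points in the family can be chosen freely. The family of all elliptic curves is not of this kind. Its branch points are the $12n$ zeros of a discriminant $4a^3+27b^2$, and they depend on only about $10n$ parameters. Here we prove homological stability for the Selmer spaces of this family and identify the stable cohomology with that of the base. We state the arithmetic application first and the geometric theorem second.

\subsection{Application: Selmer groups of elliptic curves}

Bhargava and Shankar showed that the $\nu$-Selmer group of an elliptic curve over $\QQ$ has average size $\sum_{e\mid\nu}e$ for $\nu\le5$, and they conjectured this for every $\nu$ \cite{BS}. The heuristics of \cite{PR} and \cite{BKLPR} predict all the moments, over any global field: the expected number of surjections from $\Sel_\nu(E)$ onto a finite $\ZZ/\nu$-module $A$ should be $|\Sym^2A|$.

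\begin{notation}
Let $q$ be prime to $6$. The \emph{height} of an elliptic curve over $\FF_q(t)$ is the least $n$ for which it has an equation $y^2=x^3+ax+b$ with $a,b\in\FF_q[t]$, $\deg a\le4n$ and $\deg b\le6n$. Let $\mathrm{Ell}_n(q)$ be the set of isomorphism classes of curves of height $n$.
\end{notation}

\begin{theorem}\label{thm:main}
Let $\nu>1$ be odd and let $A$ be a finite $\ZZ/\nu$-module. There are constants $q_0$ and $\eta>0$, depending only on $\nu$ and $A$, such that for every prime power $q>q_0$ prime to $|\SL_2(\ZZ/\nu)|$ we have, as $n\to\infty$,
\[
\frac1{|\mathrm{Ell}_n(q)|}\sum_{E\in\mathrm{Ell}_n(q)}|\Surj(\Sel_\nu(E),A)|=|\Sym^2A|+O_{\nu,A,q}(q^{-\eta n}).
\]
In particular, if $q$ is prime to $|\SL_2(\ZZ/\nu)|$ and large in terms of $\nu$, the average size of $\Sel_\nu(E)$ tends to $\sum_{e\mid\nu}e$.
\end{theorem}

The proof is in \S\ref{sss:proof-main}. It rests on Theorem \ref{thm:class}, which gives the same averages after imposing congruence conditions on the curve, even to a modulus whose degree is a small multiple of $n$.

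\begin{remark}[Earlier work with $q$ fixed]
De Jong bounded the average size of the $3$-Selmer group over $\FF_q(t)$ \cite{dJ}, and the $2$-Selmer group over function fields was treated in \cite{HLN,Ach}. Like \cite{BS}, these papers describe Selmer elements by explicit equations, in a way that is available only for $\nu\le5$. To our knowledge, Theorem \ref{thm:main} is the first determination, for the family of all elliptic curves over a fixed global field, of the average for any $\nu>5$ or of any higher moment of odd order.
\end{remark}

\begin{remark}[Earlier work with $q$ growing]
Landesman computed the average \cite{Lan}, and Feng, Landesman and Rains the distribution \cite{FLR}, when $q$ tends to infinity before $n$ does. Those results concern the components and the monodromy of Selmer spaces. Fixing $q$ requires control of their higher cohomology.
\end{remark}

\begin{remark}[Quadratic twists]
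For the quadratic twists of one abelian variety, the analogue of Theorem \ref{thm:main} is due to Landesman and Levy \cite{LLb}, following Ellenberg and Landesman \cite{EL}. There the Selmer spaces are finite covers of configuration spaces. As in \cite{LLa,LLb}, our $q_0$ depends on the moment, so we do not obtain the whole distribution for any single $q$.
\end{remark}

\subsection{Homological stability results}

Fix $a_0,b_0\in\overline\FF_q$ with $4a_0^3+27b_0^2\ne0$. Let $B_n$ be the variety of pairs of polynomials $a=a_0t^{4n}+\cdots$ and $b=b_0t^{6n}+\cdots$ for which $4a^3+27b^2$ is squarefree. The \emph{Selmer space} is the finite \'etale cover of $B_n$ with geometric fibers $H^1(\PP^1,\mathcal E[\nu])\otimes A$, where $\mathcal E$ is the N\'eron model of $y^2=x^3+ax+b$.

\begin{theorem}\label{thm:stable}
Let $\nu$ and $A$ be as in Theorem \ref{thm:main}. There is $\delta>0$, depending only on them, with the following property. Let $q$ be prime to $|\SL_2(\ZZ/\nu)|$, let $\ell\nmid q$ be prime, and let $X$ be a component of the Selmer space over $\overline\FF_q$. Then
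\[
H^i(B_n,\QQ_\ell)\longrightarrow H^i(X,\QQ_\ell)
\]
is an isomorphism for $i<\lfloor\delta n\rfloor$.
\end{theorem}

We deduce this in \S\ref{sss:proof-stable} from Theorem \ref{thm:vanishing}, which also allows prescribed bad fibers.

\subsection{Proof ideas}

\subsubsection{Homological stability}
The space $B_n$ does not come with the cell structure or the explicit monoid structure used for Hurwitz spaces. We also have no comparison between its cohomology in characteristic $p$ and in characteristic $0$ which is uniform in $n$. We therefore argue directly in characteristic $p$, by degenerating the equation.

Let $\cL$ be the local system of functions on the Selmer space. A finite Heisenberg group acts on $\cL$, and the expected stable cohomology comes from the vectors fixed by certain isotropic subgroups. Let $\cL^\flat$ be the quotient by these vectors. We must show that $\cL^\flat$ has no cohomology in low degree.

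At a point where a Weierstrass equation ceases to be minimal, a rational elliptic surface bubbles off. The Heisenberg group attaches a \emph{charge} to such a bubble. Unlike the zeros of the discriminant, bubbles can be moved freely while the rest of the surface stays fixed. Moving charged bubbles produces local systems without invariants. So a stratum with many charged bubbles has no cohomology in low degree.

To make use of these strata, we force $a$ and $b$ to vanish to high order at $\kappa$ fixed points, where $\kappa$ is a small multiple of $n$. By the weak Lefschetz theorem, no class of low degree is lost on restriction to this locus. At each of the $\kappa$ points, the local $H^0$ is detected by nearby charged bubbles. The K\"unneth formula converts these $\kappa$ statements in degree zero into one statement in a linear range.

\subsubsection{Counting points}
The trace formula gives Theorem \ref{thm:main} once the total Betti number of $\cL$ is known to be at most exponential in $n$. We prove this by showing that $\cL$ has, up to multiplicity, the wild ramification of a sheaf attached to a divisor function.

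\subsubsection{Sources of the ideas}
That vanishing in degree zero should force a vanishing line is the principle of \cite[\S3]{LLa}; see also \cite{EVW,ES,Ma}. Our cube in \S\ref{ss:cubes} replaces the Koszul complex used there. Mixing Selmer classes by means of auxiliary places is familiar from \cite{KMR}. Artin's vanishing theorem and local K\"unneth decompositions on spaces of polynomials are used by Sawin and Shusterman \cite{SS}. We take the local monodromy groups from Ebeling \cite{Ebe}, and the passage from Euler characteristics to Betti numbers from Katz \cite{Ka01}.

\subsection{Outline}
Section \ref{s:background} constructs Selmer spaces with local conditions and states the vanishing theorem. Section \ref{s:local} describes them near a degenerate equation. Section \ref{s:moving} treats the strata of charged bubbles, and Section \ref{s:stability} proves the vanishing theorem. We count points in Section \ref{s:count} and list open problems in Section \ref{s:questions}.

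\section{Background and notation for Selmer spaces}\label{s:background}

Fix $\nu$ and $A$, and suppose that $A$ is generated by $r\ge1$ elements. Put $G=\SL_2(\ZZ/\nu)$. The characteristic $p$ of $\FF_q$ does not divide $|G|$, so $p\nmid6\nu$. Put $K=\FF_q(t)$ and $\Lambda=\overline\QQ_\ell$ with $\ell\ne p$, and fix a faithful character $\psi:\ZZ/\nu\to\Lambda^\times$. For a $\ZZ/\nu$-module $M$, write $M^\vee=\Hom(M,\ZZ/\nu)$. Unless we say otherwise, points are geometric points and cohomology is taken over $\overline\FF_q$.

\subsection{Spaces of Weierstrass equations}

Let $V_n=H^0(\PP^1,\mathscr O(4n)\oplus\mathscr O(6n))$. For $f=(a,b)$ write $\Delta(f)=4a^3+27b^2$, let $E_f$ be the corresponding curve, and put $u\cdot f=(u^4a,u^6b)$. Let $w(f)$ be the sum of the orders of the multiple zeros of $\Delta(f)$ on $\PP^1$, with $w(f)=\infty$ if $\Delta(f)=0$.

\begin{lemma}\label{lem:codim}
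For $2\le w\le4n$, the closed set $\{w(f)\ge w\}\subset V_n$ has codimension at least $(w-1)/4$.
\end{lemma}
\begin{proof}
Fix a point $s$ and $e\ge2$. The condition $\ord_s\Delta(f)\ge e$ depends only on $f$ modulo $es$. It has codimension at least $2$, as one sees from the case $e=2$. Given $a$, it leaves at most two choices for $b$ modulo $\lceil e/2\rceil s$. So its codimension is at least $\max(2,e/2)\ge1+e/4$. If $w(f)\ge w$, then $f$ satisfies such conditions at distinct points $s_i$ with $\sum e_i\in\{w-1,w\}$. These conditions are independent, and letting each $s_i$ move costs one dimension.
\end{proof}

\begin{definition}\label{def:datum}
A \emph{local datum} consists of a finite set $\Sigma$ of places of $K$ containing $\infty$, a pair $f_v\in\mathscr O_v^2$ with $e_v:=\ord_v\Delta(f_v)<\infty$ for each $v\in\Sigma$, and a divisor $\fm=\sum_{v\in\Sigma}m_vv$ with $m_v\ge2e_v+1$. Its \emph{degree} is $d=\deg\fm$. Using the standard local trivializations of $\mathscr O(1)$, put
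\[
\widehat V_n=\{(f,u)\in V_n\times H^0(\fm,\mathscr O(n)) : f\equiv u\cdot f_v \bmod m_vv\text{ for }v\in\Sigma\}.
\]
For $d\le4n$ this is an affine space of dimension $\dim V_n-d$, on which $\mathbb G_m$ acts with weights $1,4,6$. Let $\cP=[(\widehat V_n-0)/\mathbb G_m]$ and $C=\PP^1-\Sigma$. Let
\[
j:B=B_n\hookrightarrow\cP
\]
be the open locus where $u$ is invertible and $\Delta(f)$ has only simple zeros on $C$.
\end{definition}

We assume $d\le n/|G|$ from now on. Normalizing $u(\infty)=1$ shows that $B$ is a smooth affine variety. It is nonempty, since a double zero at a given point of $C$ is a condition of codimension two. On $B$, the discriminant has $N=12n-\sum e_v\deg v$ zeros in $C$. For $\fm=\infty$ and $f_\infty=(a_0,b_0)$ we recover the space $B_n$ of the introduction.

\begin{lemma}\label{lem:monodromy}
Suppose the $j$-invariant of $E_f$ has degree $D>0$ and its multiple poles have total degree less than $D/|G|$. Then the geometric monodromy group of $E_f[\nu]$ is $G$. This applies to every point of $B_{n'}$ with $n'\ge n/2$.
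\end{lemma}
\begin{proof}
Let $G'$ be the monodromy group. The $j$-invariant factors through the modular curve attached to $\pm G'$, which has degree at most $|G|$ over the $j$-line. The hypothesis forces all its cusps to have width one. Hence $\pm G'$ contains every conjugate of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. These elements have odd order and generate $G$, so $G'=G$. On $B_{n'}$ there are at least $12n'-d$ simple poles, and the other poles have total degree at most $d$.
\end{proof}

\subsection{Selmer spaces with local conditions}

For an elliptic curve $E$ over $K_v$, let $\Kum_v(A)\subset H^1(K_v,E[\nu]\otimes A)$ be the image of the injective Kummer map from $E(K_v)\otimes A$. We use three standard facts. This functor of $A$ preserves surjections. Its order is $|H^0(K_v,E[\nu]\otimes A)|$. Its annihilator under local duality is $\Kum_v(A^\vee)$.

For $E$ over $K$, let $\Sel_A(E)\subset H^1(K,E[\nu]\otimes A)$ be defined by these local conditions at all places. If $E(K)[\nu]=0$, then $\Sel_A(E)=\Hom(A^\vee,\Sel_\nu(E))$.

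\begin{lemma}\label{lem:framing}
For $v\in\Sigma$ there is an isomorphism between $E_f[\nu]$ and $E_{f_v}[\nu]$ on the punctured formal disc at $v$, defined over $\FF_q$ and algebraic in $(f,u)\in B$. At each point of $B(\FF_q)$ it identifies the groups $\Kum_v(A)$. It is unchanged when $(f,u)$ is replaced by $(h\cdot f,hu)$, for a form $h$ which is invertible along $\Sigma$.
\end{lemma}
\begin{proof}
Let $\pi$ be a uniformizer. Lift $u$ to a unit on the formal disc and put $f_\tau=f_v+\tau(u^{-1}\cdot f-f_v)$. Then $\Delta(f_\tau)$ is $\pi^{e_v}$ times a unit. If $R$ is a smooth algebra over a finite field, a finite \'etale cover of $\Spec R[\tau]((\pi))$ whose geometric monodromy has order prime to $p$ is pulled back from $\Spec R((\pi))$. This follows from Abhyankar's lemma, because $\Aff^1$ has no such covers. Comparing $\tau=0$ and $\tau=1$ gives the isomorphism. It does not depend on the lift of $u$, since any two lifts lie on an affine line of lifts. This also proves the last assertion.

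A point of $E_{f_v}(K_v)$ with nonintegral coordinates lies in the formal group and is divisible by $\nu$. At an integral point, some partial derivative of the Weierstrass equation has order at most $e_v$. As $m_v>2e_v$, Hensel's lemma extends the point to a section of $E_{f_\tau}$. Its torsor of $\nu$-division points is constant in $\tau$, by the same argument as above. So one Kummer image is contained in the other, and they have the same order.
\end{proof}

Let $\cM$ be the sheaf on $C\times B$ of $\nu$-torsion points in the smooth locus of the Weierstrass model, and put $\cM_A=\cM\otimes A$. The stalks of $\cM$ are free, of rank two at smooth fibers and rank one at nodal fibers. Over each point of $B$, it is the direct image of $E_f[\nu]$ and is self-dual under the Weil pairing.

\begin{definition}
For $v\in\Sigma$ choose a torsor $\xi_v$ under $E_{f_v}[\nu]\otimes A$ with class in $\Kum_v(A)$. The \emph{Selmer space} $\cS=\cS_\xi\to B$ parameterizes $\cM_A$-torsors on $C$ together with isomorphisms to the $\xi_v$ on the punctured formal discs. We call these isomorphisms \emph{framings}. Let $\cL=\cL_\xi$ be the sheaf of $\Lambda$-valued functions on the fibers of $\cS$, and let $H$ be the sheaf on $B$ with fibers $H^1_c(C,\cM)$.
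\end{definition}

By tameness, $\cS$ is finite \'etale and $H$ is locally constant. By Lemma \ref{lem:monodromy}, the groups $H^0(C,\cM_A)$ and $H^2_c(C,\cM_A)$ vanish for every $A$. It follows that $H$ is free over $\ZZ/\nu$ and that $\cS$ is a torsor under $H\otimes A$. Cup product gives a symmetric pairing $H\times H\to\ZZ/\nu$, which may be degenerate, and a compatible pairing $\cS\times H\to A$. We write both as $\langle\ ,\ \rangle$. They are invariant under Frobenius.

\begin{lemma}\label{lem:selmer}
For $(f,u)\in B(\FF_q)$, the order of $\Sel_A(E_f)$ is the average over $\xi\in\prod_{v\in\Sigma}\Kum_v(A)$ of the trace of Frobenius on the stalk of $\cL_\xi$.
\end{lemma}
\begin{proof}
The N\'eron model has connected fibers over $C$. By Lang's theorem, the Kummer condition at a place of $C$ says that the torsor extends to an $\cM_A$-torsor there. Thus $\Sel_A(E_f)$ consists of the $\cM_A$-torsors on $C_{\FF_q}$ which satisfy the Kummer conditions at $\Sigma$. These torsors have no automorphisms, even geometrically. So each gives $\prod_v|H^0(K_v,\cM_A)|=\prod_v|\Kum_v(A)|$ rational points of exactly one $\cS_\xi$, and every rational point arises in this way.
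\end{proof}

\subsection{The Heisenberg action}

Give $S=A\oplus A^\vee$ its standard symplectic form. For $y=(y_1,y_2)\in H\otimes S$, define an operator on $\cL$ by
\[
(T_yF)(x)=\psi(\langle x+\tfrac12y_1,y_2\rangle)F(x+y_1).
\]
Then $T_yT_{y'}=\psi(\frac12\omega(y,y'))T_{y+y'}$, where $\omega$ is the tensor product of the forms on $H$ and $S$. In particular, isotropic subgroups of $H\otimes S$ act on $\cL$.

\begin{notation}\label{not:lagrangian}
A \emph{Lagrangian} is a subgroup $L\subset S$ with $L=L^\perp$. Lagrangians correspond to pairs $(A',\beta)$, with $A'\subset A$ a subgroup and $\beta:A'\times A'\to\ZZ/\nu$ a symmetric bilinear form, by
\[
L=\{(a,\phi):a\in A',\ \phi|_{A'}=-\beta(a,\cdot)\}.
\]
Their number is $\Xi=\Xi(A)=\sum_{A'\subset A}|\Sym^2A'|$. Put
\[
R_L=\cL^{H\otimes L},\qquad \cL^\flat=\cL\Big/\sum_LR_L.
\]
\end{notation}

\begin{lemma}\label{lem:trace}
Each $R_L$ is geometrically constant. At every point of $B(\FF_q)$, the average over $\xi$ of the trace of Frobenius on $R_L$ equals $1$.
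\end{lemma}
\begin{proof}
Let $L$ correspond to $(A',\beta)$. By Poincar\'e duality, $F\in R_L$ if and only if $F$ is supported on torsors whose image in $H^1(C,\cM_{A/A'})$ is zero and
\begin{equation}\label{eq:theta}
F(x+y)=\psi(\beta\langle x+\tfrac12y,y\rangle)F(x)\qquad\text{for }y\in H\otimes A'.
\end{equation}
Such a torsor has a unique reduction to $\cM_{A'}$. Through the framings, this determines a geometric section $\tau$ of the torsors $\xi_v/\cM_{A'}$, and so a reduction $\xi_\tau$ of $\xi$. The allowed support is therefore the disjoint union of the Selmer spaces $\cS_{\xi_\tau}$ for the group $A'$. On each of them, \eqref{eq:theta} has a line of solutions.

Choose cochains on the punctured discs which bound $\xi_\tau\cup_\beta\xi_\tau$. With these, $x\cup_\beta x$ defines a class $Q(x)\in H^2_c(C,\mu_\nu)=\ZZ/\nu$. The function $Q$ is locally constant on $\cS_{\xi_\tau}$, and $Q(x+y)=Q(x)+\beta\langle2x+y,y\rangle$. Thus $\psi(Q/2)$ is a global section spanning the line. This proves the first assertion.

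Frobenius permutes the lines as it permutes the $\tau$. Suppose that it fixes $\tau$. The map $\Kum_v(A^\vee)\to\Kum_v(A'^\vee)$ is onto, so by duality $\xi_\tau$ lies in $\Kum_v(A')$ at each $v$. Since $\beta$ maps $\Kum_v(A')$ to its annihilator, $\xi_\tau\cup_\beta\xi_\tau$ vanishes over $K_v$. We may therefore choose the bounding cochains over $K_v$, and then Frobenius fixes $\psi(Q/2)$. So the trace is the number of rational $\tau$.

Finally, the image of $\xi_v$ is uniformly distributed in $\Kum_v(A/A')$. It is trivial with probability $1/|\Kum_v(A/A')|$, and in that case it has $|\Kum_v(A/A')|$ rational sections.
\end{proof}

The next three sections prove the following result.

\begin{theorem}\label{thm:vanishing}
There is $\delta>0$, depending only on $\nu$ and $A$, such that for every local datum of degree $d\le\delta n$ and every $\xi$, the sum of the $R_L$ is direct and
\[
H^i(B_n,\cL^\flat)=0\qquad\text{for }i<\lfloor\delta n\rfloor.
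\]
\end{theorem}

\section{Local structure of Selmer spaces}\label{s:local}

\subsection{A product decomposition}

Call $z=(f,u)\in\cP$ \emph{good} if $\Delta(f)\ne0$ and the zeros of $\Delta(f)$ which are multiple or lie on $\Sigma$ have total order at most $n$. The good points form an open substack $\cP^g\supset B$. The fibers of $\widehat V_n\to V_n$ have dimension at most $d$, so Lemma \ref{lem:codim} gives
\begin{equation}\label{eq:bad}
\operatorname{codim}(\cP-\cP^g)\ge n/4-3d.
\end{equation}

For $e\ge2$, let $X(e)$ parameterize an effective divisor $W\subset C$ of degree $e$ together with a pair $\bar f$ of functions on $W$ such that $\Delta(\bar f)=0$. Let $X(e)^\circ$ be the open set where $W$ is reduced.

\begin{lemma}\label{lem:product}
Let $z$ be good, and let $s_1,\dots,s_c\in C$ be some of the multiple zeros of its discriminant, of orders $e_1,\dots,e_c$. Put $X_i=X(e_i)$. There is a variety $X_0$ with an open subset $X_0^\circ$, and a smooth neighborhood of $z$ with a smooth map to $\prod_{i=0}^cX_i$, on which the preimages of $B$ and of $\prod X_i^\circ$ agree.
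\end{lemma}
\begin{proof}
Work on $\widehat V_n$. Addition of divisors is \'etale at disjoint divisors. So \'etale locally the divisor of $\Delta(f)$ splits as $W_0+W_1+\dots+W_c+W'$. Here $W_i$ specializes to $e_is_i$ for $i\ge1$, the divisor $W_0$ accounts for the other multiple zeros and the zeros on $\Sigma$, and $W'$ stays reduced and disjoint from $\Sigma$.

Let $X_0$ parameterize $W_0$, $u$ and the restriction of $f$ to $W_0+\fm$, subject to the congruence of Definition \ref{def:datum} and to $\Delta(f)|_{W_0}=0$. Let $X_0^\circ$ be the locus where $u$ is invertible and $W_0$ is reduced away from $\Sigma$. Since $\fm+\sum W_i$ has degree at most $d+n$, the restriction of $f$ to it is arbitrary. Our neighborhood is therefore open in an affine space bundle over an open subset of $\prod X_i$.
\end{proof}

We write $B_{(z)}$ for the preimage of $B$ in the strict henselization at $z$, and $X^\circ_{i,(z)}$ for the analogous schemes in the factors. They are normal and connected. We will use the lemma together with smooth base change and the K\"unneth formula for direct images along a product of morphisms over a field \cite[Th.\ finitude]{SGA45}.

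\subsection{Comparison with braids}

We never compare the cohomology of $B$ with that of a complex variety. We only need such a comparison for the covers $\cS$ and $H$, which come from Hurwitz spaces.

\begin{lemma}\label{lem:model}
Let $z$ be good. At a point of $B_{(z)}$, the fibers of $\cS$ and $H$, with their pairings, can be identified with those of a framed sheaf $\cM$ on the complex sphere punctured at $\Sigma$. The zeros of the discriminant which specialize to a point $s$ lie in a disc $D_s$, these discs are disjoint, and the following hold.
\begin{enumerate}
\item The monodromy over $B_{(z)}$ factors through $\prod_i\pi_1(X^\circ_{i,(z)})$. Each factor acts by braids supported in its own discs, which preserve $\cM$ and are the identity on it outside those discs. Write $\Gamma_s$ for the finite group of automorphisms of $(\cS,H)$ obtained from the factor at $s\in C$.
\item For $s\in C$ put $P_s=H^1_c(D_s,\cM)\subset H$. Then $\Gamma_s$ preserves $P_s$, moves elements of $H$ by elements of $P_s$, and moves elements of $\cS$ by elements of $P_s\otimes A$. It fixes every $x\in\cS$ with $\langle x,P_s\rangle=0$. The other factors act trivially on $P_s$, and $P_s\perp P_{s'}$ for $s\ne s'$.
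\item If $(z',s')$ is a generization of $(z,s)$, then $P_{s'}\subset P_s$ and $\Gamma_{s'}\subset\Gamma_s$.
\item Along a trait specializing to $z$, the limit of $\cM$ on $\PP^1$ is modeled by the part of $\cM$ outside the discs. If the zeros in $D_s$ have distinct limits after the coordinate at $s$ is rescaled, the limit on the rescaled affine line is modeled by $\cM|_{D_s}$.
\end{enumerate}
When the points $s$ move with constant multiplicities, the resulting monodromy is computed by moving the discs in the model.
\end{lemma}
\begin{proof}
Lift $\Sigma$, with local coordinates, to a ring of Witt vectors. The local systems and torsors on the punctured discs are tame, so they lift as well. All our covers of $\PP^1$ have geometric monodromy of order prime to $p$. Hence the framed sheaves $\cM$ are parameterized by a finite \'etale cover $\Hur\to\Conf_N(C)$ over the Witt vectors. The covers $\cS$ and $H$ are pulled back along $B\to\Hur$ from finite \'etale covers of $\Hur$. Let $\iota:\Conf_N(C)\to\Sym^N\PP^1$ be the inclusion.

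We use the following form of tame specialization. Let $\cF$ be a finite locally constant sheaf on $\Conf_N(C)$ over the Witt vectors, or on its preimage in an \'etale neighborhood in $\Sym^N\PP^1$. Then $\iota_*\cF$ commutes with restriction to the geometric fibers, and it is locally constant along each family of divisors with constant multiplicities.

To see this, order the points and use the Fulton--MacPherson compactification relative to $\Sigma$; compare \cite[Appendix B]{EL}. Its boundary is a relative normal crossings divisor, along which $\cF$ is tame by Abhyankar's lemma. Each closed boundary stratum is smooth and proper over the locus of ordered tuples with a given coincidence pattern. The claim follows from \cite[XIII]{SGA1} and proper base change, after taking invariants under the symmetric group. The same reference compares the monodromy along these loci in the two characteristics.

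It follows that the components of a cover near a divisor, and the morphisms between two covers, are the same in characteristic $p$ as at a complex lift of the divisor. This identification is compatible with generization. Over $\mathbb C$, the punctured neighborhood of a divisor is a product of configuration spaces of discs. There each of our covers is split by a product of Galois closures of Hurwitz covers for the separate discs. So the same holds in characteristic $p$. Pulling back to $B_{(z)}$ gives the factorization in (1). The group $\pi_1(B_{(z)})$ surjects onto the product, by the K\"unneth formula in degree zero, so each factor preserves $\cM$. The fiber of $\cM$ at a fixed point outside the discs is constant over $B_{(z)}$, so the action on $\cM$ outside the discs is trivial.

Statements (2) and (3) are now statements about braids supported in disjoint or nested discs. Note that $\langle x,P_s\rangle=0$ says that $x$ is trivial on $D_s$, by duality on the disc. For (4), the limit is an admissible cover with group of order prime to $p$. It lifts to characteristic zero, where its restrictions to the components are the pieces obtained by cutting along the vanishing circles. The last assertion is the comparison of monodromy along a family of divisors with constant multiplicities.
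\end{proof}

\subsection{Bubbles and their charges}

\begin{definition}
A point $s\in C$ is a \emph{bubble} of $f$ if $f=(t-s)\cdot g$ with $g\in V_{n-1}$ and $\Delta(g)(s)\ne0$. The discriminant of $f$ then has order $12$ at $s$.
\end{definition}

\begin{lemma}\label{lem:bubble}
Let $s$ range over a set of bubbles of a good point. Then $\cM$ has trivial monodromy on each $\partial D_s$. It has monodromy $G$ inside each $D_s$, and also outside their union. Each $P_s$ is free of rank $10$, its radical is $M_s=H^0(\partial D_s,\cM)\cong(\ZZ/\nu)^2$, and the form on $P_s/M_s$ is perfect. The map $H\to\bigoplus_sM_s^\vee$ is surjective.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:product} we may generize, keeping the bubbles, so that $f=h\cdot g$ with $h=\prod(t-s)$ and $g$ a point of $B_{n-\deg h}$. The limit of $\cM$ on $\PP^1$ is $E_g[\nu]$, which is unramified at each $s$ and has monodromy $G$. We can also approach this point so that the limit on the rescaled line at $s$ is a general equation of height one with fiber $g(s)$ at infinity. This equation has twelve nodal fibers, so its monodromy is $G$ by Lemma \ref{lem:monodromy}.

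Capping off $D_s$ gives an exact sequence $0\to M_s\to P_s\to H^1(S^2,\cM)\to0$. The last term is free of rank $8$ and self-dual. The cokernel of $H\to\bigoplus H^1(D_s,\cM)=\bigoplus P_s^\vee$ embeds in $H^2_c$ of the outside, which vanishes.
\end{proof}

The group $M_s\otimes S$ is isotropic, and the symplectic form identifies its characters with homomorphisms $\chi:M_s\to S$. We call these \emph{charges}. A vector of charge $\chi$ is fixed by $M_s\otimes L$ exactly when $\chi(M_s)\subset L$. The operator $T_y$ shifts charges by the image of $y$ in $M_s^\vee\otimes S$, up to sign. Thus $H\otimes L$ permutes transitively the tuples of charges with values in $L$.

\begin{lemma}\label{lem:neutral}
In the situation of Lemma \ref{lem:bubble}, put $P=\sum P_s$ and let $L$ be a Lagrangian. A vector in $\cL^{P\otimes L}$ with all charges zero is determined by its values on the torsors which are trivial on every $D_s$. A braid supported in the $D_s$ and preserving $\cM$, as in Lemma \ref{lem:model}(1), acts trivially on $\cL^{P\otimes L}$.
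\end{lemma}
\begin{proof}
Let $L$ correspond to $(A',\beta)$. Such a vector is supported on those $x$ for which $\langle x,\cdot\rangle$ kills each $M_s$ and maps $P$ into $A'$. The form on $P_s/M_s$ is perfect, so some translate of $x$ by $P\otimes A'$ is orthogonal to $P$. Invariance under $P\otimes L$ determines the value at $x$ from the value at this translate.

A braid as in the statement fixes the torsors orthogonal to $P$, so it fixes the vectors of charge zero. These generate $\cL^{P\otimes L}$ under $H\otimes L$, and the braid acts trivially on $H/P$.
\end{proof}

\begin{definition}\label{def:projector}
Put $\rho=2r$ and choose generators $l_1,\dots,l_\rho$ for each Lagrangian $L$. Let $s_1,\dots,s_\rho$ be distinct bubbles of a good point. Let $e^L\in\Lambda[\bigoplus_aM_{s_a}\otimes S]$ be the projector onto the charges $(\chi_a)$ with $\chi_a(M_{s_a})=\langle l_a\rangle$ for all $a$. Let $p^L\in\End(\cL)$ be the product of $e^L$ and the projector onto the invariants of $\sum_aP_{s_a}\otimes L$. The two factors commute.
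\end{definition}

\begin{lemma}\label{lem:separate}
Let $U\subset H$ be a direct summand which contains the $P_{s_a}$ and surjects onto $\bigoplus M_{s_a}^\vee$. Then $p^L$ is injective on $\cL^{U\otimes L}$. For $L'\ne L$, the operator $p^{L'}$ kills every vector fixed by all the $M_{s_a}\otimes L$.
\end{lemma}
\begin{proof}
A vector fixed by $U\otimes L$ has charges with values in $L$, and $U\otimes L$ permutes its components transitively. So if the vector is nonzero, all these components are nonzero. For the second claim, the images of the charges selected by $p^{L'}$ generate $L'$, and $L'\not\subset L$.
\end{proof}

\subsection{Charged bubbles detect local invariants}

Choose $h_0\in\{\rho+2,\rho+3,\rho+4\}$ with $p\nmid h_0(6h_0+1)$, and put $m=6h_0+1$. The Milnor lattice of $x^3+t^m-y^2$ is even, unimodular and indefinite, of rank $2m-2$. Ebeling's theorem \cite{Ebe} says that the monodromy group of this singularity consists of all isometries of real spinor norm one. By strong approximation, its reduction modulo $\nu$ contains the image $\Omega$ of the spin group over $\ZZ/\nu$.

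\begin{lemma}\label{lem:ebeling}
Let $z$ be good, with $\ord_sa\ge m$ and $\ord_sb=m$ at a point $s\in C$. Put $U=P_s$. Then $U$ is free, its form is perfect, and $\cL^{\Gamma_s}\subset\sum_L\cL^{U\otimes L}$.
\end{lemma}
\begin{proof}
Let $c$ be the leading coefficient of $b$ at $s$. In the local factor at $s$, deform $(a,b)$ to
\[
\bigl(a-3\epsilon^{4m},\ b+c'\epsilon^{6m-6}(t-s)+\lambda\epsilon^{6m}\bigr),
\]
where $c'$ is a general constant and $\lambda$ is an indeterminate. Put $t-s=\epsilon^6\tau$ and rescale the equation by $\epsilon^{-m}$. The limit at $\epsilon=0$ is the pencil
\[
y^2=x^3-3x+c\tau^m+c'\tau+\lambda.
\]
By Lemma \ref{lem:model}(4), $U$ is $H^1_c(\Aff^1,\cM)$ for this pencil, and the action of $\Gamma_s$ on $U$ contains the monodromy in $\lambda$. The Leray spectral sequence identifies $U$ with $H^2_c$ of the affine surface, with coefficients in $\ZZ/\nu$.

Since $p\nmid6m(m-1)$, the pencil has $2m-2$ nondegenerate critical points with distinct critical values. It lifts to characteristic zero, and its singular values lift to a finite \'etale divisor. So its monodromy is the same in both characteristics \cite[XIII]{SGA1}. In characteristic zero it is a Morsification of $x^3+c\tau^m-y^2$ by terms of lower weight. Hence $U$ is the Milnor lattice modulo $\nu$, and the image of $\Gamma_s$ contains $\Omega$.

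We claim that the $\Omega$-orbit of $x\in U\otimes A$ is determined by the least $A'$ with $x\in U\otimes A'$ and the values $\beta\langle x,x\rangle$, for symmetric forms $\beta$ on $A'$. Work at one prime $l\mid\nu$ and write $A'=\bigoplus\ZZ/l^{k_i}$ with $k_1\ge k_2\ge\cdots$. Then $x$ is a tuple of at most $r$ vectors $x_i\in U/l^{k_i}$, independent modulo $l$, and we know $\langle x_i,x_{i'}\rangle$ modulo $l^{k_{i'}}$ for $i\le i'$. By Hensel's lemma, two tuples with the same invariants can be lifted, one vector at a time, to tuples over $\ZZ_l$ with the same Gram matrix. Witt's theorem gives an isometry between them. Reflections in the orthogonal complement correct its determinant and spinor norm. This proves the claim.

By induction on $A'$, the invariant functions on $U\otimes A$ are therefore spanned by the functions $1_{U\otimes A'}\,\psi(\frac12\beta\langle x,x\rangle)$. Each of these is fixed by the corresponding $U\otimes L$. Finally, $\cS$ is the product of $U\otimes A$ and $\{x:\langle x,U\rangle=0\}$, and $\Gamma_s$ acts only on the first factor.
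\end{proof}

\begin{proposition}\label{prop:detect}
Let $z$ be good, with $a$ and $b$ vanishing to order at least $m$ at $s\in C$. There is a generization $(z'',s_1,\dots,s_\rho)$ of $(z,s,\dots,s)$, with the $s_a$ distinct bubbles of $z''$, such that
\[
(p^L)_L:\cL^{\Gamma_s}\longrightarrow\bigoplus_L\cL
\]
is injective. Here $\Gamma_s$ is the group attached to $z$.
\end{proposition}
\begin{proof}
First generize to the generic point $z'$ of the irreducible locus where $a$ and $b$ are divisible by $(t-s)^m$. Lemma \ref{lem:ebeling} applies to $z'$ and gives a module $U$. Then generize to the generic point of the irreducible variety of tuples $(z'',s_1,\dots,s_\rho)$ with $a$ and $b$ divisible by $(t-s)^{m-6\rho}\prod(t-s_a)^6$. There $\ord_{s_a}b=6$, so the $s_a$ are distinct bubbles.

We have $P_{s_a}\subset U$ and $H=U\oplus U^\perp$, so $U$ surjects onto $\bigoplus M_{s_a}^\vee$. By Lemmas \ref{lem:model}(3) and \ref{lem:ebeling}, any $F\in\cL^{\Gamma_s}$ is a sum $\sum F_L$ with $F_L\in\cL^{U\otimes L}$. Lemma \ref{lem:separate} gives $p^LF=p^LF_L$, and this is zero only when $F_L=0$.
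\end{proof}

\section{Moving the bubbles}\label{s:moving}

\subsection{Two vanishing lemmas}

\begin{lemma}\label{lem:conf}
Let $\cF_1,\dots,\cF_c$ be lisse sheaves on a smooth connected curve $C'$, at least $c'$ of which have no nonzero global sections. Then $H^i(\PConf_c(C'),\boxtimes_a\cF_a)=0$ for $i<c'/2$, where $\PConf$ is the ordered configuration space.
\end{lemma}
\begin{proof}
Use the Leray spectral sequence for the inclusion into $C'^c$, as in \cite{Tot}. The $b$th direct image is a sum of restrictions of $\boxtimes\cF_a$ to diagonals of codimension $b$. Such a diagonal involves at most $2b$ indices. By the K\"unneth formula, its contribution lies in degrees at least $b+\max(0,c'-2b)\ge c'/2$.
\end{proof}

\begin{lemma}\label{lem:fiber}
Let $\pi:Y\to T$ be a smooth morphism of varieties and $\cG$ a lisse sheaf on $Y$ whose cohomology on every fiber vanishes in degrees below $c$. Then $H^i(Y,\cG\otimes\pi^*\cF)=0$ for $i<c$ and every constructible $\cF\in D^{\ge0}(T)$.
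\end{lemma}
\begin{proof}
The localization triangles express $\cF$ as an iterated extension of complexes $Ru_*\cF'[-b]$, with $b\ge0$ and $\cF'$ lisse on a smooth locally closed subvariety. By smooth base change we may assume that $T$ is smooth and $\cF$ is lisse. Now apply Poincar\'e duality on $Y$ and on the fibers, together with the Leray spectral sequence for $R\pi_!$.
\end{proof}

\subsection{Two cubes of complexes}\label{ss:cubes}

Fix $\kappa\ge1$ with $12\rho\kappa+d\le n$. Put $Y=\cP^g\times C^{\rho\kappa}$, with coordinates $s_{i,a}$ for $1\le i\le\kappa$ and $1\le a\le\rho$. For $J\subset\{1,\dots,\kappa\}$ let
\[
u_J:Y_J\hookrightarrow Y
\]
be the locally closed locus where the $s_{i,a}$ with $i\in J$ are distinct bubbles. Thus $Y_\emptyset=Y$, and $Y_{J'}\subset Y_J$ for $J\subset J'$. We omit pullback from $\cP$ in the notation. The loci $Y_J$ are nonempty, so Lemma \ref{lem:separate} with $U=H$ shows that the sum of the $R_L$ is direct.

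At each point of $Y_{\{i\}}$, Definition \ref{def:projector} gives an endomorphism $p_i^L$ of $\cL$ which commutes with the local monodromy. Under generization inside $Y_{\{i\}}$ the modules $P_{s_{i,a}}$ are unchanged, by Lemma \ref{lem:model}(3) and their constant order. Hence these endomorphisms form a section of $j_*\End(\cL)$ over $Y_{\{i\}}$. The sections for different $i$ commute on $Y_J$, by orthogonality. In the same way we obtain a lisse sheaf
\[
I_i^L=e_i^L\,\Lambda\Bigl[\bigoplus_aM_{s_{i,a}}\otimes S\Bigr]
\]
on $Y_{\{i\}}$, with a nowhere vanishing section $e_i^L$.

\begin{construction}
The sheaf of algebras $j_*\End(\cL)$ acts on $Rj_*\cL$. Define complexes on $Y$ by
\begin{align*}
\cK_J&=\bigoplus_{(L_i)_{i\in J}}Ru_{J*}\Bigl(\prod_{i\in J}p_i^{L_i}\cdot(Rj_*\cL)|_{Y_J}\Bigr),\\
\cE_J&=\bigoplus_LRu_{J*}\Bigl((Rj_*R_L)|_{Y_J}\otimes\bigotimes_{i\in J}I_i^L\Bigr).
\end{align*}
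The map $\cK_J\to\cK_{J\cup\{i\}}$ is restriction followed by $(p_i^L)_L$. The map $\cE_J\to\cE_{J\cup\{i\}}$ is restriction followed, in the summand $L$, by tensoring with $e_i^L$. These form cubical diagrams in the derived $\infty$-category. No choice of homotopies is involved, since they are induced by commuting diagrams of ordinary sheaves of modules.

The action of the group algebras maps the summand $L$ of $\cE_J$ to the summand $(L,\dots,L)$ of $\cK_J$. This is a map of cubes. Indeed, on the image of that summand, a new $p_i^L$ acts as $e_i^L$, and $p_i^{L'}$ acts by zero for $L'\ne L$ by Lemma \ref{lem:separate}. Let $\cN_J$ be the cone of $\cE_J\to\cK_J$. Then
\[
\cN_\emptyset=Rj_*\cL^\flat.
\]
\end{construction}

\subsection{Vanishing in the presence of many bubbles}

\begin{proposition}\label{prop:moving}
We have $H^i(Y,\cN_J)=0$ for $i<|J|/(2\Xi)$.
\end{proposition}
\begin{proof}
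We may assume $J\ne\emptyset$, and we may ignore the free coordinates $s_{i,a}$ with $i\notin J$. Let $s$ range over the remaining coordinates and put $h=\prod(t-s)$. Let $Y_J^\circ\subset Y_J$ be the open locus where $u$ is invertible and these bubbles are the only multiple zeros on $C$. Its points are uniquely of the form $(h\cdot g,hu')$, where $(g,u')\in B_{n-\rho|J|}$ and the $s$ are arbitrary distinct points of $C$ away from the zeros of $\Delta(g)$. This freedom is the reason for including $u$ in Definition \ref{def:datum}.

\smallskip\noindent\emph{Step 1: reduction to a lisse sheaf on $Y_J^\circ$.}
Apply Lemma \ref{lem:product} at a point of $Y_J$, with one factor for each bubble $s$. By Lemma \ref{lem:model}(1), the sheaves $\cL$ and $R_L$ are locally sums of external products. The conditions defining $Y_J$ do not involve $X_0$, and $Y_J^\circ$ is the preimage of $X_0^\circ$. By the K\"unneth formula, $\cK_J$ and $\cE_J$ are the derived direct images of their restrictions to $Y_J^\circ$. So we may compute on $Y_J^\circ$.

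Fix labels $(L_i)_{i\in J}$. By Lemma \ref{lem:neutral}, the local monodromy acts trivially on the image of $\prod p_i^{L_i}$. This image is therefore a lisse sheaf $\cG$ on $Y_J^\circ$, and the corresponding summand of $\cK_J$ is $\cG\otimes Rj_*\Lambda$.

Suppose that all the labels equal $L$, and put $M=\bigoplus M_s$. The space $\cL^{M^\perp\otimes L}$ decomposes under the characters of $(H/M^\perp)\otimes L=M^\vee\otimes L$. The group $M\otimes S/L$ permutes these characters simply transitively, and the trivial character gives $R_L$. Hence
\[
R_L\otimes\Lambda[M\otimes S/L]\xrightarrow{\ \sim\ }\cL^{M^\perp\otimes L}.
\]
It follows that $R_L\otimes\bigotimes I_i^L$ maps isomorphically to $\cG^{M^\perp\otimes L}$. Put $\cG^\flat=\cG/\cG^{M^\perp\otimes L}$ in this case, and $\cG^\flat=\cG$ if the labels are not all equal. On $Y_J^\circ$, the complex $\cN_J$ is the sum over all labels of the $\cG^\flat\otimes Rj_*\Lambda$.

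\smallskip\noindent\emph{Step 2: the monodromy of $\cG$.}
Let $L$ be a most frequent label and let $J'=\{i:L_i=L\}$, so that $|J'|\ge|J|/\Xi$. Call the bubbles indexed by $J'$ \emph{moving} and the others \emph{fixed}. Fix $(g,u')$ and the fixed bubbles. Let $C'$ be $C$ minus the fixed bubbles, and let $C''$ be $C'$ minus the zeros of $\Delta(g)$. The moving bubbles range over $\PConf_{\rho|J'|}(C'')$. By Lemma \ref{lem:framing}, the framed sheaf $\cM'$ attached to $g$ is constant over this space. We compute in the model of Lemma \ref{lem:model}, in which $\cM'$ is obtained from $\cM$ by erasing the contents of the discs.

Let $\cG'\subset\cL$ be the space of vectors which lie in the images of the $p_i^{L_i}$ for $i\notin J'$ and are fixed by $P_s\otimes L$ for every moving $s$. Let $\cG'_0\subset\cG'$ be the subspace where all moving charges are zero. We claim that $\cG'_0$ has trivial monodromy. By Lemma \ref{lem:neutral}, a vector in it is determined by its values on torsors trivial on the moving discs. Erasing those discs from such a torsor requires a choice of trivialization on each, and the result does not depend on that choice. Two torsors give the same result exactly when they differ by an element of $\bigoplus M_s\otimes A$, which acts trivially on $\cG'_0$. So $\cG'_0$ embeds equivariantly in the functions on the Selmer set with the moving discs erased. On that set, a loop of the moving bubbles acts by braids inside the fixed discs. These braids act trivially on our vectors, by Lemma \ref{lem:neutral} again. This proves the claim.

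Put $H'=H^1_c(C',\cM')$. Let $T$ be the first cohomology of $\cM'$ on $C'$ minus the moving bubbles, with compact supports at $\Sigma$ and at the fixed bubbles only. Let $T_s$ be the analogous group when only $s$ is removed. Since $H^2_c(C',\cM')=0$, there are exact sequences
\[
0\to H'\to T_s\to M_s^\vee\to0,\qquad 0\to H'\to T\to\bigoplus_{s\text{ moving}}M_s^\vee\to0.
\]
Thus $T$ is the sum of the $T_s$ amalgamated along $H'$, and $T_s$ is a local system in the single variable $s\in C''$.

The group $T$ is also the quotient of $H^1_c(C-\text{fixed discs},\cM)$ by the moving $P_s$. Therefore $T\otimes L$ acts on $\cG'$. It permutes the charges transitively, with stabilizer $H'\otimes L$, so
\[
\cG'=\Lambda[T\otimes L]\otimes_{\Lambda[H'\otimes L]}\cG'_0.
\]
Decompose $\cG'_0$ under the characters $\theta$ of $H'\otimes L$. We obtain
\begin{equation}\label{eq:external}
\cG=\bigoplus_\theta\cG'_{0,\theta}\otimes\Bigl(\boxtimes_{s\text{ moving}}\ \cF_{s,\theta}\Bigr),
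\end{equation}
where, for $s=s_{i,a}$, the sheaf $\cF_{s,\theta}$ is the part of $\Lambda[T_s\otimes L]\otimes_{\Lambda[H'\otimes L]}\theta$ on which the charge has image $\langle l_a\rangle$.

If all labels are equal, the term $\theta=1$ is $\cG^{M^\perp\otimes L}$. Otherwise this term is zero by Lemma \ref{lem:separate}, because the action of $H'\otimes L$ includes that of $M_s\otimes L$ for each fixed bubble $s$. In both cases $\cG^\flat$ is the sum of the terms of \eqref{eq:external} with $\theta\ne1$.

\smallskip\noindent\emph{Step 3: many factors have no invariants.}
Let $\theta\ne1$, and choose $a$ such that $\theta$ is nontrivial on $H'\otimes l_a$. We claim that $H^0(C'',\cF_{s,\theta})=0$ for $s=s_{i,a}$ and every $i\in J'$.

Let $o$ be the order of $l_a$. By duality, $\theta(y\otimes l_a)=\psi(\langle x,y\rangle)$ for a nonzero class $x\in H^1(C',\cM')$ killed by $o$. Let $\Pi$ be the kernel of the surjection $\pi_1(C'')\to G$. We have $H^1(G,(\ZZ/\nu)^2)=0$, because $-1\in G$ and $\nu$ is odd. So $x$ restricts to a nonzero homomorphism $\Pi\to M_s$. Its image is a $G$-submodule, and hence equals $M_s[o']$ for some $o'\mid o$ with $o'>1$.

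The sheaf $\cF_{s,\theta}$ is a sum of lines indexed by charges $\chi_0\otimes l_a$, where $\chi_0\in M_s^\vee$ is primitive modulo $o$. The dual of $T_s$ classifies $\cM'$-torsors on $C'$ with a trivialization at $s$. Its fiber over the class $x$ is the fiber of the torsor $x$ at $s$. Hence $\gamma\in\Pi$ acts on the line indexed by $\chi_0$ through $\psi(\pm\chi_0(x(\gamma)))$. This character is nontrivial, since $\chi_0$ does not vanish on $M_s[o']$. The claim follows.

\smallskip\noindent\emph{Step 4: the factor $Rj_*\Lambda$.}
Along $Y_J^\circ$ the divisor of the discriminant has the canonical summands $12s$. The construction of Lemma \ref{lem:product} and the K\"unneth formula therefore give $Rj_*\Lambda=\bigotimes_s\mathscr D_s$ on all of $Y_J^\circ$. Here $\mathscr D_s$ is the pullback, under $(12s,f|_{12s})$, of the derived direct image of $\Lambda$ from $X(12)^\circ$ to $X(12)$.

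The smooth group scheme of units on $W$ acts on $X(12)$ and preserves $X(12)^\circ$. Acting by the unit $h/(t-s)$ and using smooth base change, we see that $\mathscr D_s$ is pulled back from the variety of triples $(g,u',s)$. It lies in $D^{\ge0}$ and has $\mathscr H^0(\mathscr D_s)=\Lambda$.

Thus the cohomology sheaf of $Rj_*\Lambda$ in degree $b$ is a sum of sheaves, each of which depends only on $(g,u')$ and at most $b$ of the bubbles. For one such sheaf, project to the variety recording $(g,u')$, those bubbles, and the fixed bubbles. This projection is smooth. By Steps 2 and 3, on each fiber $\cG^\flat$ is a sum of external products with at least $|J'|-b$ factors having no invariants. By Lemmas \ref{lem:conf} and \ref{lem:fiber}, this sheaf contributes only in degrees at least $b+(|J'|-b)/2\ge|J|/(2\Xi)$.
\end{proof}

\section{Homological stability for Selmer spaces}\label{s:stability}

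Put $k=\lfloor\delta n\rfloor$ and $\kappa=(2\Xi+1)k$. We choose $\delta$ so small that $d\le\delta n$ implies
\begin{equation}\label{eq:parameters}
d\le n/|G|,\qquad12\rho\kappa+d\le n,\qquad k+2m\kappa+3d\le n/4.
\end{equation}
Since $m\le6\rho+25$, the choice depends only on $\nu$ and $A$. Fix distinct points $t_1,\dots,t_\kappa\in C(\overline\FF_q)$. Let $Z\subset\cP$ be the locus where $a$ and $b$ vanish to order at least $m$ at every $t_i$. Put $Z^g=Z\cap\cP^g$, and embed $Z^g$ in $Y$ by setting $s_{i,a}=t_i$.

\subsection{A weak Lefschetz theorem}

\begin{lemma}\label{lem:lefschetz}
The restriction map $H^i(B,\cL^\flat)\to H^i(Z^g,Rj_*\cL^\flat)$ is injective for $i<k$.
\end{lemma}
\begin{proof}
Put $D=\dim\cP$, $c=2m\kappa$ and $\cF=Rj_*\cL^\flat$. Then $\cF\in{}^pD^{\ge D}$. The locus $Z$ is defined by $c$ homogeneous equations. So its complement is covered by $c$ open substacks, all of whose intersections are quotients of affine varieties by finite groups. Artin's vanishing theorem \cite[\S4.1]{BBD} and the Mayer--Vietoris spectral sequence give $H^i_c(\cP-Z,\cF)=0$ for $i\le D-c$. Hence restriction to $Z$ is injective in these degrees.

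Restriction to a hypersurface lowers perverse degree by at most one \cite[4.1.10]{BBD}, so $\cF|_Z\in{}^pD^{\ge D-c}$. Its cohomology with supports in $Z-Z^g$ therefore vanishes in degrees below $D-c-\dim(Z-Z^g)$. This number is at least $k$, by \eqref{eq:bad} and \eqref{eq:parameters}.
\end{proof}

\subsection{The cube along the degenerate locus}

For a cube $(\cF_J)$, write $\operatorname{tfib}_J\cF$ for the total fiber of the face $(\cF_{J'})_{J'\supset J}$.

\begin{proposition}\label{prop:stalk}
The stalks of $\operatorname{tfib}_J\cN$ along $Z^g$ lie in degrees at least $\kappa-|J|-1$.
\end{proposition}
\begin{proof}
It suffices to prove the bound $\kappa-|J|$ for $\cK$ and for $\cE$. Fix $z\in Z^g$ and apply Lemma \ref{lem:product} to the points $t_1,\dots,t_\kappa$. Near $z$, the locus $Y_{\{i\}}$ is the preimage of a locally closed subset $X_i'\subset X_i\times C^\rho$, and $Y_J$ is the intersection of these preimages for $i\in J$.

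Let $\mathcal J_i$ be the semidirect product of $\Gamma_{t_i}$ with the Heisenberg group of $P_{t_i}\otimes S$. By Lemma \ref{lem:model}(2), the actions of the finite groups $\mathcal J_i$ on $\cL$ commute with one another and with the monodromy of the factor $X_0$. So $\cL$ is locally a direct sum of external products
\[
\cL_0\boxtimes\cL_1\boxtimes\dots\boxtimes\cL_\kappa,
\]
where $\cL_i$ is a representation of $\mathcal J_i$ for $i\ge1$. By Lemma \ref{lem:model}(3), the projector $p_i^L$ lies in the group algebra of the $i$th Heisenberg group. That algebra is a local system pulled back from the $i$th factor. By the K\"unneth formula in degree zero, the section $p_i^L$ is pulled back from $X_i'$. In particular, it preserves each summand and acts only on $\cL_i$.

By the K\"unneth formula, the stalk of the cube $\cK$ at $z$ is thus a direct sum of cubes of the form
\begin{equation}\label{eq:tensorcube}
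K_0\otimes\bigotimes_{i=1}^\kappa\,[K_i\longrightarrow K_i'].
\end{equation}
Here $K_i=R\Gamma(X^\circ_{i,(z)},\cL_i)$. To form $K_i'$, restrict the derived direct image of $\cL_i$ to $X_i'$, take the sum of the images of the $p_i^L$, push forward to $X_i\times C^\rho$, and take the stalk. All these complexes lie in $D^{\ge0}$.

We have $H^0(K_i)=\cL_i^{\Gamma_{t_i}}$. An element which dies in $H^0(K_i')$ is killed by every $p_i^L$ at every generization lying in $X_i'$. Tensoring it with nonzero vectors in the other factors and applying Proposition \ref{prop:detect}, we see that it is zero. So the fiber of $K_i\to K_i'$ lies in $D^{\ge1}$. The total fiber of the $J$th face of \eqref{eq:tensorcube} is a tensor product of $\kappa-|J|$ such fibers with complexes in $D^{\ge0}$. This proves the bound for $\cK$.

The sheaf $R_L$ is constant, and $I_i^L$ is pulled back from $X_i'$. So the stalk of $\cE$ is also a sum of cubes \eqref{eq:tensorcube}. In degree zero the $i$th map sends $1$ to $e_i^L$. It is injective because $X_i'$ contains a generization of our point, by Proposition \ref{prop:detect}. The bound for $\cE$ follows in the same way.
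\end{proof}

\subsection{Completing the proofs}

\subsubsection{Proof of Theorem \ref{thm:vanishing}}
We saw in \S\ref{ss:cubes} that the sum of the $R_L$ is direct. Form the fiber sequence
\[
\cN'\longrightarrow\cN_\emptyset\longrightarrow\cN''=\operatorname*{holim}_{|J|\ge2\Xi k}\cN_J.
\]
By Proposition \ref{prop:moving}, $R\Gamma(Y,\cN'')$ is a finite homotopy limit of complexes in $D^{\ge k}$. So it lies in $D^{\ge k}$.

For any $c$, the fiber of the map from $\operatorname{holim}_{|J|\ge c}\cN_J$ to $\operatorname{holim}_{|J|\ge c+1}\cN_J$ is $\bigoplus_{|J|=c}\operatorname{tfib}_J\cN$. Hence $\cN'$ is an iterated extension of the $\operatorname{tfib}_J\cN$ with $|J|<2\Xi k$. By Proposition \ref{prop:stalk}, its restriction to $Z^g$ lies in $D^{\ge k}$.

Let $\alpha\in H^i(B,\cL^\flat)$ with $i<k$. Its pullback to $H^i(Y,\cN_\emptyset)$ maps to zero in $H^i(Y,\cN'')$, so it lifts to $H^i(Y,\cN')$. Its restriction to $Z^g$ therefore comes from $H^i(Z^g,\cN')=0$. By Lemma \ref{lem:lefschetz}, $\alpha=0$. \qed

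\subsubsection{Proof of Theorem \ref{thm:stable}}\label{sss:proof-stable}
We may assume that $\delta n\ge1$ and that $a_0,b_0\in\FF_q$. Take $\fm=\infty$, $f_\infty=(a_0,b_0)$ and $\xi$ trivial. Then $\cS=H\otimes A$ surjects onto the Selmer space of the introduction. So the sheaf of functions on $X$ is a subsheaf of $\cL$. It is the sum of $\Lambda$ and a sheaf with no constant constituent. The monodromy is finite and the $R_L$ are constant, so the second summand is a direct summand of $\cL^\flat$. Now apply Theorem \ref{thm:vanishing}. \qed

\section{Application to the moments of Selmer groups}\label{s:count}

In this section $c_1,c_2,\dots$ are constants depending only on $\nu$ and $A$.

\subsection{The unstable cohomology}

We recall a notion from \cite{SY}. Two virtual constructible sheaves on a variety, with finite coefficient fields of characteristic different from $p$, have \emph{the same wild ramification} if the following holds. On each stratum of some stratification, and for some normal compactification of that stratum, every element of $p$-power order in a finite inertia quotient has fixed spaces of the same virtual dimension on the two sheaves. This relation is preserved by direct images with compact support \cite{Vid,Yat}. It implies equality of compactly supported Euler characteristics, by a theorem of Deligne \cite{Ill,SY}.

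\begin{lemma}\label{lem:betti}
We have $\sum_i\dim H^i(B,\cL)\le c_1^n$.
\end{lemma}
\begin{proof}
Let $F$ be the polynomial of degree $N$ obtained from $\Delta(f)$ by removing its factors at $\Sigma$. We first compare $\cL$ with the sheaf $\cL'$ of functions on the cover $B'\to B$ which labels each root of $F$ by an element of $A$.

Let $X\subset B$ be a smooth subvariety and let $l\mid\nu$ be prime. On $C\times X$ the sheaf $\cM/l$ is lisse of rank two off $\{F=0\}$ and lisse of rank one on $\{F=0\}$. Its monodromy groups have order prime to $p$. So it has the same wild ramification as the virtual sheaf $2\FF_l-\FF_{l,\{F=0\}}$. Push forward to $X$, and choose strata and compactifications which work for all $l\mid\nu$. We find that an inertia element $\sigma$ of $p$-power order satisfies
\[
\dim(H/l)^\sigma=\operatorname{cyc}(\sigma)-2\chi(C),
\]
where $\operatorname{cyc}(\sigma)$ is its number of cycles on the roots of $F$. Since $p\nmid\nu$, the element $\sigma$ has a fixed point on the torsor $\cS$, and taking $\sigma$-invariants is exact. So $\sigma$ has $|A|^{\operatorname{cyc}(\sigma)-2\chi(C)}$ fixed points on $\cS$. It has $|A|^{\operatorname{cyc}(\sigma)}$ fixed points on $B'$. Applying Deligne's theorem to the two permutation sheaves modulo $\ell$ gives
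\begin{equation}\label{eq:euler}
\chi(X,\cL)=|A|^{-2\chi(C)}\chi(X,\cL').
\end{equation}

Embed $B$ as a closed subvariety of an affine space of dimension $O(n)$. As coordinates take the coefficients of $f$, $u$, $u^{-1}$, $F$, and of the unique $g_1,g_2$ with $g_1F+g_2F'=1$ and $\deg g_2<N$. There are $O(n)$ equations, of bounded degree. Let $X_i$ be a general linear section of dimension $i$, with $X_{i-1}\subset X_i$. The preimage of $X_i$ in $B'$ parameterizes factorizations of $F$ into a constant and $|A|$ monic polynomials. It is a disjoint union of at most $(N+1)^{|A|}$ varieties, each defined by $O(n)$ equations of bounded degree in $O(n)$ variables.

By Bombieri's bound for the total degree of a zeta function \cite{Bom}, a variety defined by $r'$ equations of degree at most $d'$ in $n'$ variables has $|\chi_c|\le(4d'+9)^{n'+r'}$. Since $|\chi(C)|\le d+2$, equation \eqref{eq:euler} gives $|\chi(X_i,\cL)|\le c_2^n$.

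We finish as in \cite{Ka01}. The affine weak Lefschetz theorem \cite[3.4.1]{Ka93} and Artin's vanishing theorem say that the cohomology of the pair $(X_i,X_{i-1})$ with coefficients in $\cL$ is concentrated in degree $i$. Hence
\[
\dim H^i(B,\cL)\le\dim H^i(X_i,\cL)\le|\chi(X_i,\cL)|+|\chi(X_{i-1},\cL)|,
\]
and we sum over $i$.
\end{proof}

\subsection{Counting points}

\begin{theorem}\label{thm:class}
Let $q$ be prime to $|G|$. For every local datum over $\FF_q$ of degree $d\le\delta n$,
\[
\Bigl|\sum_{(f,u)\in B_n(\FF_q)}\bigl(|\Sel_A(E_f)|-\Xi(A)\bigr)\Bigr|\le c_1^n\,q^{\dim B_n-\lfloor\delta n\rfloor/2}.
\]
\end{theorem}
\begin{proof}
By Lemmas \ref{lem:selmer} and \ref{lem:trace}, and because the sum of the $R_L$ is direct, each term is the average over $\xi$ of the trace of Frobenius on $\cL^\flat_\xi$. The sheaf $\cL^\flat_\xi$ has finite monodromy. Geometrically it is the complement of a constant sheaf in a permutation sheaf, so it is self-dual. By Theorem \ref{thm:vanishing} and Poincar\'e duality, its compactly supported cohomology vanishes in degrees above $2\dim B_n-\lfloor\delta n\rfloor$. The bound now follows from the trace formula, Deligne's bound on weights \cite{Del}, and Lemma \ref{lem:betti}.
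\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}\label{sss:proof-main}
Let $n$ be large. Put $w=\lfloor\delta n/100\rfloor$ and $D=\dim V_n$.

We first discard the equations with $w(f)\ge w$. If $\Delta(f)\ne0$, such an equation has $\Delta(f)=F_1^2F_2^3F_3$ for binary forms $F_i$ with $2\deg F_1+3\deg F_2\ge w$. For fixed degrees, this is a system of $O(n)$ equations of bounded degree. By B\'ezout's theorem, the closure of its projection to $V_n$ has total degree at most exponential in $n$. By Lemma \ref{lem:codim}, it has dimension at most $D-(w-1)/4$. So there are at most $c_3^nq^{D-(w-1)/4}$ such equations over $\FF_q$.

For any $f\in V_n(\FF_q)$ with $\Delta(f)\ne0$, Selmer classes are unramified outside the at most $12n$ zeros of $\Delta(f)$. By tameness and the Hochschild--Serre spectral sequence, both $|\Sel_A(E_f)|$ and $|\Hom(A^\vee,\Sel_\nu(E_f))|$ are at most $c_4^n$. The discarded equations therefore contribute at most $(c_3c_4)^nq^{D-(w-1)/4}$.

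To each remaining $f$ attach a local datum as follows. Let $\Sigma$ consist of $\infty$ and the multiple zeros of $\Delta(f)$, put $f_v=f$, and put $m_v=2e_v+1$. Its degree is at most $3w+3\le\delta n$. Call two equations equivalent if they have the same $\fm$ and agree modulo $\fm$ up to the action of a unit. There are at most $q^{3(3w+3)+2}$ equivalence classes.

For a given class, the rational points of the preimage of $B_n$ in $\widehat V_n$ map onto the class, with fibers of constant size. This preimage has dimension at most $D$. By Theorem \ref{thm:class}, the sum of $|\Sel_A(E_f)|-\Xi(A)$ over the class has absolute value at most $c_1^nq^{D-\lfloor\delta n\rfloor/2}$. Moreover $\Sel_A(E_f)=\Hom(A^\vee,\Sel_\nu(E_f))$ on the class, by Lemma \ref{lem:monodromy}.

Whether $f$ is minimal at every place depends only on its class. Summing over the minimal classes and restoring the discarded equations, we get
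\[
\sum_{f\in V_n(\FF_q)\text{ minimal}}\bigl(|\Hom(A^\vee,\Sel_\nu(E_f))|-\Xi(A)\bigr)=O_q\bigl(c_5^n\,q^{D-\delta n/400}\bigr).
\]
For $q>c_5^{800/\delta}$ the right side is $O_q(q^{D-\delta n/800})$.

At least half of $V_n(\FF_q)$ consists of minimal equations with nonzero discriminant, since failure of minimality at $v$ has probability $q^{-10\deg v}$ when $\deg v\le n$. The set $\mathrm{Ell}_n(q)$ is the set of $\FF_q^\times$-orbits of these equations. Every orbit has size $(q-1)/2$ unless $ab=0$, and equations with $ab=0$ are among those discarded. Hence the average of $|\Hom(A^\vee,\Sel_\nu(E))|$ over $\mathrm{Ell}_n(q)$ is
\[
\sum_{A'\subset A}|\Sym^2A'|+O_q(q^{-\delta n/800}).
\]
Finally, $|\Hom(A^\vee,\Sel_\nu(E))|=|\Hom(\Sel_\nu(E),A)|=\sum_{A'\subset A}|\Surj(\Sel_\nu(E),A')|$. Applying the estimate to every subgroup of $A$ and inducting on $|A|$ gives the first assertion of the theorem. The second is the estimate for $A=\ZZ/\nu$, since $\Xi(\ZZ/\nu)=\sum_{e\mid\nu}e$. \qed

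\section{Further questions}\label{s:questions}

\subsection{The hypotheses on $\nu$ and $q$}

We used that $\nu$ is odd to define the operators $T_y$, to classify orbits, and to prove $H^1(G,(\ZZ/\nu)^2)=0$. We used $p\nmid|G|$ wherever we needed tameness.

\begin{question}
Does Theorem \ref{thm:main} hold for every $\nu$ and all large $q$ prime to $\nu$? Can $q_0$ be chosen independently of $A$?
\end{question}

\subsection{Other families}

The proof needs a kind of singular point which can be moved freely, and large monodromy at one sufficiently degenerate point. Both are natural features of families cut out by a weighted homogeneous discriminant.

\begin{question}
Does the analogue of Theorem \ref{thm:stable} hold for Jacobians of hyperelliptic curves of fixed genus? More generally, for which discriminant maps does the pullback of a Hurwitz space, with possibly nonabelian group, have the stable cohomology of the base?
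\end{question}

\end{document}
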